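\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\nc}{\newcommand}
\nc{\ggo}{\mathfrak{g}} \nc{\hg}{\mathfrak{h}} \nc{\kg}{\mathfrak{k}} \nc{\ug}{\mathfrak{u}}
\nc{\zg}{\mathfrak{z}} \nc{\qg}{\mathfrak{q}} \nc{\rg}{\mathfrak{r}} \nc{\ngo}{\mathfrak{n}}
\nc{\ag}{\mathfrak{a}} \nc{\dca}{\mathcal{D}} \nc{\sca}{\mathcal{S}}
\nc{\RR}{\mathbb{R}} \nc{\CC}{\mathbb{C}} \nc{\HH}{\mathbb{H}} \nc{\FF}{\mathbb{F}} \nc{\ZZ}{\mathbb{Z}}
\nc{\la}{\langle} \nc{\ra}{\rangle} \nc{\unm}{\tfrac12} \nc{\unc}{\tfrac14} \nc{\Yb}{\overline{Y}}
\nc{\ad}{\operatorname{ad}} \nc{\tr}{\operatorname{tr}} \nc{\Ric}{\operatorname{Ric}}
\nc{\scal}{\operatorname{scal}} \nc{\End}{\operatorname{End}} \nc{\pr}{\operatorname{pr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
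\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Critical values of the moment map]{On the critical values of the moment map for Lie algebras of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the square norm $F_n$ of the moment map on the variety of $n$-dimensional Lie algebras, for all $n$ at once. The values of $4/F_n$ at critical points form, together with $0$, a closed well-ordered set $\dca$ of order type $\omega^\omega$, whose set of accumulation points is exactly $\dca+1$. The dimension of a nilpotent critical point without abelian factor is bounded in terms of its critical value. This gives an analogue of the J{\o}rgensen--Thurston theorem for homogeneous Einstein manifolds of negative scalar curvature, with the defect in Cheng's eigenvalue inequality in place of the volume. The proof rests on a compactness theorem for almost critical points which is uniform in the dimension.
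\end{abstract}

\maketitle

\section{Introduction}

Let $L_n$ be the projective variety of Lie brackets on $\CC^n$, and let $F_n$ be the square norm of the moment map for the action of $\mathrm{GL}(n)$. Building on work of F. Kirwan \cite{K} and L. Ness \cite{N}, J. Lauret \cite{L1} studied the critical points of $F_n$, which index a stratification of $L_n$, and reduced their description to the nilpotent case. Over $\RR$, the nilpotent critical points are the {\it nilsolitons}, that is, the nilradicals of Einstein solvmanifolds \cite{L2}. C. B\"ohm and R. Lafuente \cite{BL} proved that every homogeneous Einstein manifold of negative scalar curvature is such a solvmanifold. To understand these manifolds one therefore has to understand the critical points of $F_n$ for every $n$.

The following facts are known when $n$ is fixed.
\begin{itemize}
\item There are finitely many eigenvalue types of critical points, and hence finitely many critical values, all rational \cite{H,L1}.
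\item One has $4/n\leq F_n\leq 12$ on $L_n$, and the algebras attaining these bounds are known \cite{L1}.
\item Nilsolitons are classified for $n\leq 7$ (see \cite{W,FC}).
\item The best Ricci pinching on a unimodular solvable Lie group of real type is governed by these finitely many critical values \cite{LW}.
\end{itemize}
Adding an abelian factor to a critical point does not change its critical value. It thus makes sense to ask how the critical points of all dimensions fit together. Which numbers occur as limits of critical values? What does a critical point of very large dimension look like? Does any finiteness survive? Our aim is to answer these questions.

Fix $\FF=\RR$ or $\CC$, and let $\dca$ consist of $0$ and of the numbers $4/F_n([\mu])$, where $n$ is arbitrary and $\mu$ is an $n$-dimensional Lie algebra over $\FF$ which is a critical point of $F_n$. For a real nilsoliton, $4/F_n=\scal^2/||\Ric||^2$.

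\begin{theorem}\label{main}
\quad
\begin{itemize}
\item[(i)] $\dca$ is a closed and well-ordered subset of $\RR$.
\item[(ii)] The set of accumulation points of $\dca$ is $\dca+1$.
\item[(iii)] For every integer $k\geq 1$, the set $\dca\cap[0,k)$ has order type $\omega^k$. Hence $\dca$ has order type $\omega^\omega$.
\item[(iv)] For every $s\in\dca$ there exists $N$ such that each nilpotent critical point with $4/F_n=s$, whatever $n$ is, is the direct sum of an abelian Lie algebra and a Lie algebra of dimension at most $N$.
\end{itemize}
\end{theorem}

By (iv), the nilsolitons with a given pinching constant form a compact set up to scaling, isometry and Euclidean factors. One should compare the theorem of J{\o}rgensen and Thurston (see \cite{T,G}): the volumes of complete hyperbolic $3$-manifolds form a closed well-ordered set of order type $\omega^\omega$, and each volume is attained finitely many times.

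Theorem \ref{main} has a purely Riemannian form. Let $\lambda_0(M)$ denote the bottom of the spectrum of the Laplacian. If $M$ is complete and noncompact with $\Ric=-g$, then $4\lambda_0(M)\leq\dim M-1$ by Cheng's inequality \cite{C}, and equality holds for real hyperbolic spaces. We call
$$
\dim M-1-4\lambda_0(M)
$$
the {\it defect} of $M$. On a homogeneous manifold, Perelman's invariant is $\lambda=\scal+4\lambda_0$.

\begin{theorem}\label{geom}
Let $\FF=\RR$. Each of the following sets, taken over all dimensions, equals $\dca$:
\begin{itemize}
\item[(i)] the set of values of $-\lambda$ on homogeneous Ricci solitons $\Ric=-g+\mathcal{L}_Xg$;
\item[(ii)] the set of defects of homogeneous Einstein manifolds with $\Ric=-g$.
\end{itemize}
The defect of an Einstein solvmanifold bounds both the codimension of its nilradical and the dimension of the nilradical modulo abelian factors.
\end{theorem}

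For instance, $\CC H^{m+1}$ and $\HH H^{m+1}$ have defects $\frac{m}{m+2}$ and $\frac{3m}{m+3}$. We also describe the first interval $\dca\cap[0,1)$, and the corresponding algebras, up to finitely many types (Corollary \ref{first}).

Both theorems follow from a compactness result (Theorem \ref{comp}) for almost critical Lie algebras with bounded $4/F_n$ and unbounded dimension. Along a subsequence, one can delete finitely many directions so that what remains converges to a {\it finite dimensional} nilsoliton plus an abelian factor. The deleted directions play the role of cusps. They are of two kinds, with limiting Ricci eigenvalue $-1$ or $+1$, and each of them contributes exactly $1$ to the limit of $4/F_n$.

Well-ordered sets of values have been found for several invariants of tensors \cite{BDR,CHNVZ}, and $4/F_n$ is closely related to Derksen's $G$-stable rank \cite{D}. Our argument is of a different kind. Well-ordering holds here for all skew-symmetric algebras, while our proofs of closedness and of parts (ii)--(iv) use the Jacobi identity. We note two limitations. The results do not decide which nilpotent Lie algebras admit a nilsoliton, and the constants obtained by compactness are not effective.

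In Section \ref{ident} we fix the notation and prove two identities for the moment map. They are used in Section \ref{graded} to remove the two kinds of cusps from a graded algebra. Section \ref{almost} contains the compactness theorem, and Theorem \ref{main} is deduced in Section \ref{values}. Finally, in Section \ref{riem}, we prove Theorem \ref{geom} and give an application to the Ricci flow.

\section{Two identities for the moment map}\label{ident}

By an {\it algebra} we mean a finite dimensional inner product space $\ggo$ over $\FF$ with a skew-symmetric bilinear map $\mu:\ggo\times\ggo\to\ggo$. All tensors carry the Hilbert--Schmidt norm, obtained by summing over all ordered tuples from an orthonormal basis $\{e_i\}$. We set $A_i=\ad_\mu e_i$ and
$$
Y_\mu=\unm\sum_i A_i^*A_i-\unc\sum_i A_iA_i^*.
$$
Equivalently,
\begin{equation}\label{Y}
\la Y_\mu x,x\ra=\unm\sum_i||\mu(e_i,x)||^2-\unc\sum_{ij}|\la\mu(e_i,e_j),x\ra|^2.
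\end{equation}
Thus $Y_\mu=-\frac18{\rm M}_\mu$ in the notation of \cite{L1}, and $4/F_n=(\tr Y_\mu)^2/\tr Y_\mu^2$. If $\mu$ is a real nilpotent Lie algebra, then $Y_\mu=-\Ric$.

For $E\in\End(\ggo)$, let $\delta_\mu(E)=\mu(E\cdot,\cdot)+\mu(\cdot,E\cdot)-E\mu(\cdot,\cdot)$. The kernel of $\delta_\mu$ consists of the derivations, $\delta_\mu(I)=\mu$, and
\begin{equation}\label{mm}
\tr Y_\mu E=\unc\la\delta_\mu(E),\mu\ra.
\end{equation}
The {\it Jacobiator} of $\mu$ is
$$
J_\mu(x,y,z)=\mu(\mu(x,y),z)+\mu(\mu(y,z),x)+\mu(\mu(z,x),y).
$$
Note that $\delta_\mu(\ad_\mu x)=J_\mu(x,\cdot,\cdot)$. By the Cauchy--Schwarz inequality, the maps $\mu\mapsto Y_\mu$ and $\mu\mapsto J_\mu$ are Lipschitz on bounded sets, with constants independent of $\dim\ggo$. The trace norm of $Y_\mu$ is at most $\frac34||\mu||^2$.

\begin{definition}
We set
$$
s(\mu)=\tr Y_\mu=\unc||\mu||^2, \qquad \epsilon(\mu)=||\delta_\mu(I-Y_\mu)||.
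$$
A Lie algebra with $\epsilon(\mu)=0$ is called a {\it soliton}, and a {\it nilsoliton} if it is nilpotent. Abelian algebras are included.
\end{definition}

It follows from (\ref{mm}) that
\begin{equation}\label{trace}
|s(\mu)-\tr Y_\mu^2|\leq\unc\,\epsilon(\mu)\,||\mu||.
\end{equation}
By \cite[Proposition 3.2, Lemma 3.4]{L1}, the critical points of $F_n$ among Lie algebras are the nonzero solitons, up to scaling. For these, $4/F_n=s(\mu)=\tr Y_\mu^2$. Hence
$$
\dca=\{s(\mu):\mu\ \mbox{is a soliton}\}.
$$
An orthogonal direct sum of solitons is a soliton, so $\dca$ is closed under addition. We use two more facts from \cite[Theorem 3.5, Proposition 3.7, Theorem 4.7]{L1}, which pass to $\FF=\RR$ by complexification:
\begin{itemize}
\item in each dimension there are finitely many possible spectra of $Y_\mu$ for solitons;
\item $I-Y_\mu$ is positive definite for a nilsoliton.
\end{itemize}

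\begin{example}\label{basic}
In what follows the bases are orthonormal, $1\leq i\leq m$ and $c^2=\frac{2}{m+2}$.

(i) The bracket $\mu(x,y)=\sqrt2\,y$ is a soliton with $s=1$.

(ii) The Heisenberg algebra $\mu(u_i,w_i)=cz$ is a nilsoliton with $s=\frac{m}{m+2}$. The eigenvalue of $Y_\mu$ is $-\frac{m}{m+2}$ on $z$ and $\frac{1}{m+2}$ on the $u_i$ and $w_i$.

(iii) The algebra $\mu(a,u_i)=cw_i$ is also a nilsoliton with $s=\frac{m}{m+2}$. The eigenvalue of $Y_\mu$ is $\frac{m}{m+2}$ on $a$, $\frac1{m+2}$ on the $u_i$, and $-\frac1{m+2}$ on the $w_i$.
\end{example}

Given a skew-symmetric bilinear form $\theta$ on $\ggo$, define an operator $W_\theta\geq 0$ and a $3$-form $\partial_\mu\theta$ by
\begin{align*}
\la W_\theta x,x\ra&=\sum_i|\theta(x,e_i)|^2,\\
\partial_\mu\theta(x,y,z)&=\theta(\mu(x,y),z)+\theta(\mu(y,z),x)+\theta(\mu(z,x),y).
\end{align*}
For $E\in\End(\ggo)$ we write $L_E\theta=\theta(E\cdot,\cdot)+\theta(\cdot,E\cdot)$, so that
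\begin{equation}\label{LE}
\la L_E\theta,\theta\ra=2\tr EW_\theta.
\end{equation}
Part (i) of the next lemma is essentially \cite[Lemma 3.1]{L1}. Part (ii) is a Weitzenb\"ock type formula which does for central extensions what (i) does for derivations.

\begin{lemma}\label{two}
For any algebra $\mu$, any $A\in\End(\ggo)$ and any skew-symmetric form $\theta$,
\begin{itemize}
\item[(i)] $4\tr Y_\mu[A,A^*]=||\delta_\mu(A)||^2-||\delta_\mu(A^*)||^2$;
\item[(ii)] $4\tr Y_\mu W_\theta=\sum_i||L_{A_i^*}\theta||^2-\frac13||\partial_\mu\theta||^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i). The formula $\pi(E)\mu=-\delta_\mu(E)$ defines a representation of $\mathfrak{gl}(\ggo)$ with $\pi(E)^*=\pi(E^*)$. Apply (\ref{mm}) to $E=[A,A^*]$.

(ii). We have $L_E^*=L_{E^*}$ and $[L_{A^*},L_A]=L_{[A,A^*]}$. If $P=\sum A_iA_i^*$ and $Q=\sum A_i^*A_i$, then (\ref{LE}) gives
\begin{equation}\label{two1}
\sum_i||L_{A_i}\theta||^2-\sum_i||L_{A_i^*}\theta||^2=2\tr (P-Q)W_\theta.
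\end{equation}
Let $\tau(x,y,z)=\theta(\mu(y,z),x)$. Then $||\tau||^2=\tr PW_\theta$ and
$$
L_{\ad_\mu x}\theta=(\partial_\mu\theta-\tau)(x,\cdot,\cdot).
$$
Since $\partial_\mu\theta$ is the sum of the three cyclic permutations of $\tau$, we have $\la\partial_\mu\theta,\tau\ra=\frac13||\partial_\mu\theta||^2$. Therefore
$$
\sum_i||L_{A_i}\theta||^2=\tr PW_\theta+\tfrac13||\partial_\mu\theta||^2.
$$
Substituting this in (\ref{two1}) and using $4Y_\mu=2Q-P$, we obtain (ii).
\end{proof}

\section{Graded algebras}\label{graded}

A {\it graded algebra} is an algebra with an orthogonal decomposition $\ggo=\bigoplus_{t\in\RR}\ggo_t$ such that $\mu(\ggo_t,\ggo_u)\subset\ggo_{t+u}$. Let $\Yb$ be the operator which equals $1-t$ on $\ggo_t$, and set
$$
\rho(\mu)=||Y_\mu-\Yb||.
$$
A graded Lie algebra with $\rho(\mu)=0$ is a soliton. Conversely, a soliton is graded by the eigenspaces of $I-Y_\mu$, and then $\rho(\mu)=0$. We do not assume the Jacobi identity in the four lemmas below. The first two are quantitative versions of arguments in \cite[Theorems 3.5 and 4.7]{L1}.

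\begin{lemma}\label{neg}
If $\ggo_t\ne 0$ for some $t<0$ and $\rho(\mu)\leq\min\{\unm,\unc|t|\}$, then $||J_\mu||^2\geq 2|t|$.
\end{lemma}

\begin{proof}
Let $x\in\ggo_t$ be a unit vector and $A=\ad_\mu x$. By (\ref{Y}),
$$
\unm||A||^2\geq\la Y_\mu x,x\ra\geq 1-t-\rho(\mu)\geq\unm.
$$
As $[\Yb,A]=-tA$, we have $\tr\Yb[A,A^*]=|t|\,||A||^2$. Lemma \ref{two}, (i), now gives
$$
\unc||J_\mu||^2\geq\tr Y_\mu[A,A^*]\geq(|t|-2\rho(\mu))||A||^2\geq\unm|t|. \qedhere
$$
\end{proof}

\begin{lemma}\label{zero}
Assume that all degrees are nonnegative, and let $\nu$ be the restriction of $\mu$ to $\ug=\bigoplus_{t>0}\ggo_t$. Then $||J_\nu||\leq||J_\mu||$ and
$$
\rho(\nu)^2\leq\rho(\mu)^2+\unc||J_\mu||^2.
$$
\end{lemma}

\begin{proof}
The first assertion is clear. Let $B_a=\ad_\mu a|_\ug$, where $a$ runs over an orthonormal basis of $\ggo_0$, and let $C=\unm\sum_a[B_a,B_a^*]$. By (\ref{Y}), the compression of $Y_\mu$ to $\ug$ is $Y_\nu-C$.

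Each $B_a$ commutes with $\Yb$, so $\tr\Yb C=0$. Moreover, $\delta_\nu(B_a)$ is a restriction of $J_\mu(a,\cdot,\cdot)$, so $\tr Y_\nu C\leq\frac18||J_\mu||^2$ by Lemma \ref{two}, (i). Hence
$$
\rho(\mu)^2\geq||(Y_\nu-\Yb|_\ug)-C||^2\geq\rho(\nu)^2-\unc||J_\mu||^2. \qedhere
$$
\end{proof}

\begin{lemma}\label{center}
Let $\zg\subset\ggo_2$ be a central subspace with orthonormal basis $\{z_\alpha\}$. On $\hg=\zg^\perp$ write $\mu=\nu+\sum\theta_\alpha z_\alpha$, where $\nu$ takes values in $\hg$, and let $W=\sum W_{\theta_\alpha}$. Then $||J_\nu||\leq||J_\mu||$ and
$$
\rho(\nu)^2+\unc||W||^2\leq\rho(\mu)^2+\tfrac1{12}||J_\mu||^2.
$$
\end{lemma}

\begin{proof}
On $\hg$ we have $J_\mu=J_\nu+\sum(\partial_\nu\theta_\alpha)z_\alpha$. This proves the first assertion, and by Lemma \ref{two}, (ii), it also gives $\tr Y_\nu W\geq-\frac1{12}||J_\mu||^2$.

The form $\theta_\alpha$ pairs degree $t$ only with degree $2-t$. Thus $L_{\Yb}\theta_\alpha=0$, and $\tr\Yb W=0$ by (\ref{LE}). By (\ref{Y}), the compression of $Y_\mu$ to $\hg$ is $Y_\nu+\unm W$. Therefore
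$$
\rho(\mu)^2\geq||(Y_\nu-\Yb|_\hg)+\unm W||^2\geq\rho(\nu)^2+\unc||W||^2-\tfrac1{12}||J_\mu||^2. \qedhere
$$
\end{proof}

We now show that, once degree $0$ and the center in degree $2$ are gone, the Jacobi identity forces most of $\ggo_1$ to split off.

\begin{lemma}\label{core}
Assume that all degrees are positive, and that $||\ad_\mu z||\geq\kappa||z||$ for some $\kappa>0$ and all $z\in\ggo_2$. Let $d$ be the codimension of $\ggo_1$. Then there is a graded bracket $\mu'$ on $\ggo$ with
$$
||\mu-\mu'||\leq||J_\mu||/\kappa,
$$
which is the orthogonal direct sum of a graded algebra of dimension at most $d(d+1)^2$ and an abelian algebra contained in $\ggo_1$.
\end{lemma}

\begin{proof}
Let $K=\ggo_1^\perp$. As the degrees are positive, $\mu(\ggo_1,\ggo)\subset K$. Hence
$$
\rg_0=\{v\in\ggo_1:\mu(v,K)=0\}
$$
has codimension at most $d^2$ in $\ggo_1$. If $v,v'\in\rg_0$ and $x\in\ggo$, then $\mu(v',x)$ and $\mu(x,v)$ lie in $K$. Consequently
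$$
J_\mu(v,v',x)=\mu(\mu(v,v'),x).
$$
Since $\mu(v,v')\in\ggo_2$, summing over orthonormal bases gives $\kappa\,||\mu|_{\rg_0\times\rg_0}||\leq||J_\mu||$.

Let $\pr$ be the orthogonal projection onto $\rg_0$, and set $\mu'=\mu-\mu(\pr\cdot,\pr\cdot)$. Consider
$$
\rg=\{v\in\rg_0:\ \mu(v,\ggo_1\cap\rg_0^\perp)=0,\ \ v\perp\mu(K,K)\}.
$$
This subspace is central for $\mu'$. It is orthogonal to the image of $\mu'$, because the degree one part of that image is contained in the span of $\mu(K,K)$. Its codimension in $\ggo$ is at most $d+d^2+d^3+d^2=d(d+1)^2$.
\end{proof}

The case without error terms is already of interest.

\begin{proposition}\label{rank}
A nilsoliton $\mu$ with $\operatorname{rank}Y_\mu=d$ is the orthogonal direct sum of an abelian algebra and a nilsoliton of dimension at most $d(d+1)^2$.
\end{proposition}

\begin{proof}
Grade $\ggo$ by $I-Y_\mu$. The degrees are positive, $\rho(\mu)=0$, and $\ggo_1$ has codimension $d$. Let $\zg$ be the intersection of $\ggo_2$ with the center. Lemma \ref{center} gives $W=0$, so $\zg$ is orthogonal to the image of $\mu$. Then $Y_\mu$ vanishes on $\zg$ by (\ref{Y}). But $Y_\mu=-I$ on $\ggo_2$, so $\zg=0$. Lemma \ref{core} now applies for some $\kappa>0$, with $\mu'=\mu$.
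\end{proof}

\section{Almost critical points in high dimensions}\label{almost}

We now state the compactness theorem.

\begin{theorem}\label{comp}
Let $(\ggo^m,\mu_m)$ be Lie algebras of arbitrary dimensions such that $s(\mu_m)$ is bounded and $\epsilon(\mu_m)\to 0$. After passing to a subsequence, there exist integers $p,q\geq 0$, a finite dimensional nilsoliton $(\kg,\gamma)$ and orthogonal decompositions
$$
\ggo^m=\qg^m\oplus\zg^m\oplus\kg\oplus\rg^m, \qquad \dim\qg^m=p,\quad\dim\zg^m=q,
$$
with the following properties. Let $\Yb_m=I\oplus(-I)\oplus Y_\gamma\oplus 0$.
\begin{itemize}
\item[(i)] $||Y_{\mu_m}-\Yb_m||\to 0$, and $s(\mu_m)$ converges to $\bar s=s(\gamma)+p+q$.
\item[(ii)] The distance from $\gamma\oplus 0$ to the bracket on $\kg\oplus\rg^m$ obtained from $\mu_m$ by restriction and orthogonal projection tends to $0$.
\end{itemize}
If the $\mu_m$ are solitons, then in addition, for large $m$:
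\begin{itemize}
\item[(iii)] $I-\Yb_m$ is a derivation of $\mu_m$, and $\bar s-s(\mu_m)=||Y_{\mu_m}-\Yb_m||^2$.
\item[(iv)] If $p=q=0$, then $Y_{\mu_m}=\Yb_m$.
\end{itemize}
\end{theorem}

The first step concerns the spectra. List the positive eigenvalues of $Y_{\mu_m}$ in decreasing order and the negative ones in increasing order, with multiplicities, and complete both lists with zeros. The trace norms are bounded, so the $i$-th entry of each list is $O(1/i)$, uniformly in $m$. After passing to a subsequence, both lists therefore converge in $\ell^2$. Let $\Sigma$ be the set consisting of $0$ and the entries of the two limits. It is compact and can accumulate only at $0$.

\begin{lemma}\label{finite}
$\Sigma$ is finite.
\end{lemma}

\begin{proof}
Take an orthonormal basis of eigenvectors of $Y_{\mu_m}$, with eigenvalues $y_i$, and let $c_{ij}^k$ be the structure constants of $\mu_m$. Then
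\begin{equation}\label{eps}
\epsilon(\mu_m)^2=\sum_{ijk}(1-y_i-y_j+y_k)^2\,|c_{ij}^k|^2.
\end{equation}
Let $\sigma_m$ be the measure on $\RR^3$ which places the mass $\unc|c_{ij}^k|^2$ at $(y_i,y_j,y_k)$ for each $i,j,k$. These measures have bounded mass and uniformly bounded support, so we may assume that they converge weakly to some $\sigma$. By (\ref{eps}), $\sigma$ is supported on
$$
T=\{(a,b,c)\in\Sigma^3:a+b-c=1\}.
$$
Let $\varphi$ be a continuous function which vanishes near $0$. Applying (\ref{mm}) to $E=\varphi(Y_{\mu_m})$ and letting $m\to\infty$, we get
\begin{equation}\label{test}
\sum\bar y\,\varphi(\bar y)=\int_T\big(\varphi(a)+\varphi(b)-\varphi(c)\big)\,d\sigma,
\end{equation}
where $\bar y$ runs over the entries of the limit lists.

We claim that all but finitely many elements of $T$ are of one of the forms
\begin{equation}\label{forms}
(1,u,u),\qquad(u,1,u),\qquad(u,-u,-1).
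\end{equation}
Indeed, each triple in $T$ has a coordinate of absolute value at least $\frac13$, and there are finitely many choices for the position and the value of this coordinate. Once these are fixed, the other two coordinates satisfy an equation $u\pm v=e$, with $e$ fixed. If $e=0$, the triple is as in (\ref{forms}). If $e\ne 0$, then $|u|$ or $|v|$ is at least $|e|/2$, which leaves finitely many possibilities. This proves the claim.

Suppose that $\Sigma$ is infinite. Then we can choose a limit entry whose absolute value $t$ differs from $0$, from $1$, and from the absolute values of all coordinates of the exceptional triples. Choose $\varphi$ odd, with $\varphi(t)=1$, and vanishing near $0$ and on $\Sigma\setminus\{\pm t\}$. The integrand in (\ref{test}) vanishes on the exceptional triples and on those in (\ref{forms}). The left hand side is at least $t$, which is a contradiction.
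\end{proof}

\begin{proof}[Proof of Theorem \ref{comp}]
We pass to subsequences without further mention. Define $\Yb_m$ by replacing each eigenvalue of $Y_{\mu_m}$ by its limit, keeping the eigenvectors. By Lemma \ref{finite}, for large $m$ the operator $\Yb_m$ has finite rank and nonzero spectrum independent of $m$, and $||Y_{\mu_m}-\Yb_m||\to 0$. Let $\ggo_t^m$ be the eigenspace of $I-\Yb_m$ with eigenvalue $t$. The dimensions of the $\ggo^m_t$ with $t\ne 1$ do not depend on $m$.

Call a sequence of graded algebras {\it admissible} if the norms of the brackets are bounded, $\rho\to 0$ and $||J||\to 0$. Admissibility is preserved when the brackets are changed by graded terms of norm $o(1)$.

{\it Step 1: the grading.} Discard the structure constants of $\mu_m$ which are not compatible with the decomposition $\bigoplus\ggo_t^m$. Since $\Sigma$ is finite, for large $m$ the corresponding numbers $|1-y_i-y_j+y_k|$ are bounded away from $0$. By (\ref{eps}), the discarded part has norm $O(\epsilon(\mu_m))$. We thus obtain an admissible sequence. By Lemma \ref{neg}, it has no negative degrees.

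{\it Step 2: degree zero.} Let $\qg^m=\ggo_0^m$, and restrict the brackets to $\ug^m=\bigoplus_{t>0}\ggo^m_t$. The resulting sequence is admissible by Lemma \ref{zero}.

{\it Step 3: degree two.} Identify the spaces $\ggo_2^m$ isometrically with a fixed space. We may assume that the forms $z\mapsto||\ad z||^2$ converge on it, where $\ad$ refers to the bracket of $\ug^m$. Let $\zg^m$ be the kernel of the limit form. Replace the bracket of $\ug^m$ by its composition, in both arguments, with the orthogonal projection onto $\hg^m=\ug^m\cap(\zg^m)^\perp$. This is a graded change of norm $o(1)$, and it makes $\zg^m$ central. By Lemma \ref{center}, the induced brackets $\nu_m$ on $\hg^m$ form an admissible sequence.

If $z\in\hg^m$ has degree $2$, then $\ad z$ takes values in degrees greater than $2$, so it is not affected by the passage to the quotient by $\zg^m$. Hence there is $\kappa>0$ such that $||\ad_{\nu_m}z||\geq\kappa||z||$ for all such $z$ and all large $m$.

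{\it Step 4: the core.} By Lemma \ref{core}, after a graded change of norm $o(1)$ we have $\hg^m=\kg^m\oplus\rg^m$. Here $\rg^m$ is an abelian factor of degree $1$ and $\dim\kg^m$ is bounded. We may identify all the $\kg^m$ with one graded inner product space $\kg$, and assume that their brackets converge to some $\gamma$. Then $J_\gamma=0$ and $\rho(\gamma)=0$, and the degrees of $\kg$ are positive. Therefore $\gamma$ is a nilsoliton, and $\Yb_m=I\oplus(-I)\oplus Y_\gamma\oplus 0$.

Part (ii) holds by construction. By (\ref{trace}),
$$
\lim s(\mu_m)=\lim\tr Y_{\mu_m}^2=\tr\Yb_m^2=p+q+s(\gamma),
$$
which completes the proof of (i).

Assume now that the $\mu_m$ are solitons. For large $m$ nothing is discarded in Step 1, so $I-\Yb_m$ is a derivation. By (\ref{mm}),
$$
\tr Y_{\mu_m}\Yb_m=\tr Y_{\mu_m}=\tr Y_{\mu_m}^2=s(\mu_m).
$$
Expanding $||Y_{\mu_m}-\Yb_m||^2$, we obtain (iii).

If moreover $p=q=0$, then Steps 2 and 3 change nothing. Neither does Step 4, since $J_{\mu_m}=0$. So $\mu_m$ is the sum of an abelian algebra and a soliton of bounded dimension. The nonzero spectrum of $Y_{\mu_m}$ then takes finitely many values. As it converges, it is eventually equal to its limit, and (iv) follows.
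\end{proof}

\begin{example}\label{glue}
Every triple $(\gamma,p,q)$ is the limit of a sequence of nilsolitons: take the sum of $\gamma$, of $p$ copies of Example \ref{basic}, (iii), and of $q$ copies of Example \ref{basic}, (ii).

In general, the core is not a direct factor of the algebras in the sequence. Consider
$$
\mu(a,x)=cy,\qquad\mu(a,u_i)=cw_i,\qquad\mu(x,y)=\sqrt{2/3}\,z,
$$
where $1\leq i\leq m$ and $c^2=\frac2{m+3}$. With $h=\frac1{m+3}$, the eigenvalues of $Y_\mu$ on $a,x,y,z,u_i,w_i$ are
$$
1-2h,\quad\tfrac13+h,\quad\tfrac13-h,\quad-\tfrac13,\quad h,\quad-h.
$$
This is a three-step nilsoliton with $s=\frac43-2h$. In the limit $p=1$ and $q=0$, and the core is the Heisenberg algebra spanned by $x,y,z$.
\end{example}

\section{The set of critical values}\label{values}

Let $\sca\subset\dca$ be the set of values of $s$ on nilsolitons. Theorem \ref{comp}, (i), applied to a constant sequence, shows that $\dca\subset\sca+\ZZ_{\geq 0}$. The opposite inclusion follows from Example \ref{basic}, (i). Thus
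\begin{equation}\label{DS}
\dca=\sca+\ZZ_{\geq 0}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mu_m$ be solitons with $s(\mu_m)\to\bar s$. We pass to a subsequence as in Theorem \ref{comp}.

(i). We have $\bar s=s(\gamma)+p+q\in\dca$ by (\ref{DS}), so $\dca$ is closed. By Theorem \ref{comp}, (iii), $s(\mu_m)\leq\bar s$ for large $m$. Hence $\dca$ contains no strictly decreasing sequence.

(ii). If $s(\mu_m)\ne\bar s$ for all $m$, then $p+q\geq 1$ by parts (iii) and (iv) of Theorem \ref{comp}. Therefore $\bar s\in\dca+1$. Conversely, if $d\in\dca$, then the numbers $d+\frac m{m+2}$ lie in $\dca$ and increase to $d+1$.

(iii). By (ii) and induction, the $k$-th derived set of $\dca$ is $\dca+k$, whose least element is $k$. Since $\dca$ is closed, its order isomorphism with an ordinal is a homeomorphism. The least element of the $k$-th derived set of an ordinal is $\omega^k$, and the assertion follows.

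(iv). Suppose that $s(\mu_m)=s$ for all $m$. Theorem \ref{comp}, (iii), gives $Y_{\mu_m}=\Yb_m$ for large $m$, so the nonzero spectrum is eventually constant along the subsequence. This shows that solitons with a given value of $s$ have only finitely many nonzero spectra. In particular, the rank of $Y_\mu$ is bounded on them, and Proposition \ref{rank} concludes the proof.
\end{proof}

It follows from (\ref{DS}) and Example \ref{glue} that $\dca$ is the closure of $\sca$. We now look at the first interval.

\begin{corollary}\label{first}
There exists $N$ such that every soliton with $s(\mu)<1$ is, up to an abelian factor, one of the following:
\begin{itemize}
\item[(a)] a Heisenberg algebra;
\item[(b)] a nilpotent Lie algebra with an abelian ideal of codimension one;
\item[(c)] a nilpotent Lie algebra of dimension at most $N$.
\end{itemize}
In particular, $\dca\cap[0,1)$ is the union of $\{\frac m{m+2}:m\geq 0\}$ and a finite set.
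\end{corollary}

\begin{proof}
If $\tr Y_\mu^2<1$, then the derivation $I-Y_\mu$ is positive definite, so $\mu$ is nilpotent. Suppose that the statement fails. Then there are solitons $\mu_m$ with $s(\mu_m)<1$, not as in (a) or (b), whose dimensions modulo abelian factors tend to infinity. By Theorem \ref{main}, (iv), each value of $s$ occurs for finitely many $m$. By Theorem \ref{main}, (i) and (ii), we obtain $s(\mu_m)\to 1$.

In Theorem \ref{comp} we must then have $p+q=1$ and $s(\gamma)=0$. So for large $m$, the derivation $I-\Yb_m$ defines a grading in which $\ggo_1^m$ has codimension one. If $p=1$, then $\ggo^m=\ggo^m_0\oplus\ggo^m_1$, and $\ggo_1^m$ is an abelian ideal. If $q=1$, then $\ggo^m=\ggo^m_1\oplus\ggo^m_2$, and $\mu_m$ is a Heisenberg algebra plus an abelian factor. Both cases were excluded.

In case (a), $s=\frac m{m+2}$ by Example \ref{basic}. In case (b), let $k_1,\dots,k_r$ be the sizes of the Jordan blocks of the action on the ideal. The types listed in \cite[Section 5]{L1} give $s=\frac m{m+2}$ with $m=\sum\binom{k_i+1}{3}$. Case (c) contributes finitely many values.
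\end{proof}

\section{Einstein manifolds and the Ricci flow}\label{riem}

In this section $\FF=\RR$. We use the following results.
\begin{itemize}
\item Every homogeneous expanding Ricci soliton is isometric to a solvsoliton \cite{BL}. This is a simply connected solvable Lie group with a left invariant metric such that $\Ric=cI+D$ for some derivation $D$.

\item Let $c=-1$, and let $\ag\oplus\ngo$ be the orthogonal decomposition of the Lie algebra of a solvsoliton, with $\ngo$ the nilradical. Define $H$ by $\la H,x\ra=\tr\ad x$. Then $\ngo$ is a nilsoliton in the sense of Section \ref{ident}, $\Ric|_\ag=-I$, and $\Ric|_\ngo$ is $\Ric_\ngo$ minus the symmetric part of $\ad H|_\ngo$ \cite[Theorem 4.8]{L3}.

\item Every nilsoliton of positive dimension is the nilradical of an Einstein solvmanifold with $\Ric=-I$ and $\dim\ag=1$ \cite[Proposition 4.3]{L3}.

\item A simply connected solvable Lie group with a left invariant metric satisfies $4\lambda_0=||H||^2$ \cite{P}. The number $||H||$ is also its Cheeger constant \cite{PS}.
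\end{itemize}

\begin{proof}[Proof of Theorem \ref{geom}]
A flat solvsoliton has $\lambda=0$. For a nonflat homogeneous soliton the constant $c$ is determined by the metric, so we may work with a solvsoliton with $c=-1$. Taking traces, we get $\scal=-\dim\ag-s(\ngo)-||H||^2$. Hence
$$
-\lambda=\dim\ag+s(\ngo).
$$
This number lies in $\dca$ by (\ref{DS}). Every element of $\dca$ is attained by the product of a nilsoliton with hyperbolic planes, which proves (i).

If $\Ric=-g$, then $\scal=-\dim M$. Also $\ag\ne 0$, since $I-Y$ is positive definite on a nilsoliton. The defect is therefore
$$
-\lambda-1=(\dim\ag-1)+s(\ngo)\in\dca.
$$
Every element of $\dca$ is attained by the product of an Einstein solvmanifold with $\dim\ag=1$ and hyperbolic planes, which proves (ii). Finally, a given defect leaves finitely many possibilities for the pair $(\dim\ag,s(\ngo))$, and Theorem \ref{main}, (iv), applies.
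\end{proof}

Since Theorem \ref{comp} allows almost critical points, it also controls the Ricci flow with constants which do not depend on the dimension.

\begin{corollary}
For all $C,\eta>0$ there exists $T$ with the following property. Let $g(t)$, $t\geq 0$, be a left invariant Ricci flow on a simply connected nilpotent Lie group of any dimension, and assume that $\scal^2\leq C||\Ric||^2$ along the flow. Then the set of times at which $-2t\scal(g(t))$ is at distance at least $\eta$ from $\dca$ has measure at most $T$ with respect to $dt/t$.
\end{corollary}

\begin{proof}
Up to isometry, $g(t)$ is given by the bracket flow $\mu'=-\delta_\mu(Y_\mu)$ \cite{L4}. By (\ref{mm}),
$$
s(\mu)'=-2\tr Y_\mu^2\leq-\tfrac2C\,s(\mu)^2.
$$
Hence $\nu=\sqrt{2t}\,\mu$ satisfies $s(\nu)=-2t\scal\leq C$. Moreover, $2t\,\nu'=\delta_\nu(I-Y_\nu)$. By (\ref{mm}) again, this is the gradient of the function $\Phi(\nu)=2s(\nu)-\tr Y_\nu^2$. Since $\Phi(\nu)=0$ at $t=0$ and $\Phi(\nu)\leq 2C$, we obtain
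$$
\int_0^\infty\epsilon(\nu)^2\,\frac{dt}{t}\leq 4C.
$$
By Theorem \ref{comp}, (i), and (\ref{DS}), there exists $\epsilon_0=\epsilon_0(C,\eta)>0$ such that every Lie algebra with $s\leq C$ and $\epsilon<\epsilon_0$ satisfies $\operatorname{dist}(s,\dca)<\eta$. We can thus take $T=4C/\epsilon_0^2$.
\end{proof}

\end{document}
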